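\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cp}{{\rm cp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\F}{\mathbb F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\begin{document}

\title[A cubic Brauer-Fowler bound]{A cubic Brauer-Fowler bound without the classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brauer and Fowler showed in 1955 that a finite group $G$ with at least two classes of involutions has an involution $t$ with $|G|<|C_G(t)|^3$. For simple groups with one class of involutions their bound is factorial, and the known polynomial bounds depend on the classification of finite simple groups.

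We prove, without the classification, that every finite group $G$ containing a Klein $4$-group has an involution $t$ with
$$|G|<\tfrac74\,|C_G(t)|^3.$$
It follows that every finite group of even order has an involution $t$ with $[G:F(G)]<\frac74|C_G(t)|^3$. The exponent $3$ is optimal.

The proof combines a count of involutions with a new inequality for involutory automorphisms of groups of odd order. The count also applies to groups of finite Morley rank, for which there is no classification. If such a group contains a Klein $4$-group, then some involution centralizer has at least a quarter of its rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group of even order, and let $c$ be the largest order of an involution centralizer in $G$. Brauer and Fowler \cite{BF} proved that $|G|<c^3$ if $G$ has two non-conjugate involutions. For a simple group with only one class of involutions, they obtained the much weaker estimate
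$$|G|\le \bigl(c(c+1)/2\bigr)!\,.$$

Guralnick and Robinson \cite[Theorem 2]{GR} showed that $[G:F(G)]<c^3$ in all cases, where $F(G)$ is the Fitting subgroup. They handle the simple groups with one class of involutions by means of the classification of finite simple groups (see also \cite{Y}). The closest classification-free result known to us is \cite[Theorem 1.3]{GR2}. It says that, for fixed $n$ and $\epsilon>0$, only finitely many simple groups $G$ have an involution centralizer $C$ with $[C:O_{2'}(C)]=n$ and $|G|>(1+\epsilon)m|C|^2$, where $m$ is the number of involutions in $C$. The exceptions there depend on $n$. For other work on the order of groups with one class of involutions, see \cite{AMS,Be,HM}.

We know of no earlier classification-free bound which is polynomial in $c$ alone. Our main result is such a bound, with the correct exponent.

\begin{theorem}\label{main}
Let $G$ be a finite group containing a Klein $4$-group, and let $t$ be an involution of $G$ with $|C_G(t)|$ maximal. Then
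$$|G|<\tfrac74\,|C_G(t)|^3 .$$
\end{theorem}

No proof in this paper uses the classification. The only deep result needed for Theorem \ref{main} is the odd order theorem \cite{FT}. In the case not covered by Brauer and Fowler we prove a more precise statement.

\begin{theorem}\label{oneclass}
Let $G$ be a finite group which contains a Klein $4$-group and has one conjugacy class of involutions. Suppose that the centralizer of an involution $t$ has order $c$ and contains $m$ involutions. Then
$$[G:C_G(t)]\le c^2+2+3(m-1)(c-m).$$
\end{theorem}

For $G=\SL(2,q)$ with $q=2^a\ge4$, the two sides are $q^2-1$ and $q^2+3q-4$. So Theorem \ref{oneclass} is asymptotically exact for these groups. They also show that in Theorem \ref{main} the exponent cannot be reduced and the constant cannot be less than $1$. With the help of the Brauer-Suzuki theorem \cite{BS} we can include the groups with no Klein $4$-group.

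\begin{theorem}\label{fitting}
Every finite group $G$ of even order has an involution $t$ with
$$[G:F(G)]<\tfrac74\,|C_G(t)|^3 .$$
In particular, every non-Abelian finite simple group $G$ has an involution $t$ with $|G|<\frac74|C_G(t)|^3$.
\end{theorem}

What is new in Theorems \ref{main} and \ref{fitting} is their independence from the classification. We do not recover the constant $1$ of \cite{GR}. When there are several classes of involutions, we say nothing about the smaller centralizers.

We describe the idea of the proof. As in Bachmann's reflection geometry, regard involutions as points, and regard the involutions inverting a given element $x$ as a line. The count of Brauer and Fowler shows that a typical line has at least about $|G|/c^2$ points. We show that it has at most about $c$ points. To do so, we take an involution $b$ which commutes with one point of the line, and we join $b$ to the other points. The midpoints of these joins give a map from $C_G(x)$ to a set of size $c$. This map is related to the one used by Bray \cite{Br} and in \cite{BBC}, and counting involutions in cosets of a large subgroup is a method of Bender \cite{Be}. The fibres of the map are controlled by the first part of the following result.

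\begin{theorem}\label{odd}
Let $L$ be a finite group of odd order, and let $t$ be an automorphism of $L$ with $t^2=1$. Write $k(X)$ for the number of conjugacy classes of $X$.
\begin{enumerate}
\item[(i)] If $D\le L$ and $t$ inverts no non-identity element of $D$, then $|D|\,k(D)\le |C_L(t)|^2$.
\item[(ii)] We have $[L:F(L)]\,k(L/F(L))\le |C_L(t)|^2$.
\end{enumerate}
\end{theorem}

The subgroup $D$ in (i) is not assumed to be $t$-invariant. Part (ii) improves the bound $[L:F(L)]\le|C_L(t)|^3$ of \cite[Theorem 3]{GR}.

The counting argument can also be carried out for groups of finite Morley rank, where the simple groups have not been classified.

\begin{theorem}\label{morley}
Let $G$ be a group of finite Morley rank containing a Klein $4$-group. Then $\rk G\le 4\rk C_G(t)$ for some involution $t\in G$.
\end{theorem}

Section \ref{aux} contains notation and standard facts. In section \ref{linear} we prove an inequality for linear groups of odd order, from which Theorem \ref{odd} is deduced in section \ref{oddproof}. Sections \ref{reductions} and \ref{count} contain the proofs of Theorems \ref{main}--\ref{fitting}; from sections \ref{linear} and \ref{oddproof} they need only the statement of Theorem \ref{odd}. Theorem \ref{morley} is proved in section \ref{ranked}.

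\section{Some auxiliary results}\label{aux}

All groups are finite until section \ref{ranked}, and we use freely that groups of odd order are solvable. For a group $X$, put
$$w(X)=|X|\,k(X),\qquad \cp(X)=k(X)/|X|.$$
Thus $w(X)$ is the number of ordered commuting pairs in $X$, so it does not increase on passing to a subgroup. The inequalities $k(X)\le[X:Y]k(Y)$ and $k(X)\le k(N)k(X/N)$ of Gallagher \cite{Ga} give the first lemma.

\begin{lemma}\label{gallagher}
If $Y\le X$ and $N\lhd X$, then
$$w(X)\le [X:Y]^2w(Y),\qquad w(X)\le w(N)w(X/N),\qquad \cp(X)\le\cp(N)\cp(X/N).$$
\end{lemma}

Suppose that a group $\langle t\rangle$ of order $2$ acts, perhaps trivially, on a group $X$ of odd order. The involutions of $X\langle t\rangle$ are the elements $tx$ with $x^t=x^{-1}$, and they are conjugate under $X$ by Sylow's theorem. So the number of elements of $X$ inverted by $t$ is
$$i(X)=[X:C_X(t)].$$
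Every $t$-invariant subset of $X$ of odd size contains a fixed point of $t$. Hence, if $N\lhd X$ is $t$-invariant, then
$$|C_X(t)|=|C_N(t)|\,|C_{X/N}(t)|,\qquad i(X)=i(N)\,i(X/N).$$
We also recall that $[X,t,t]=[X,t]$. The next lemma is the basic count of \cite{BF}.

\begin{lemma}\label{inverted}
In this situation, $i(X)^2\le w(X)$.
\end{lemma}

\begin{proof}
There are $i(X)^2$ ordered pairs $(s,s')$ of involutions in $X\langle t\rangle$, and each has product in $X$. If $ss'=x$, then $s$ inverts $x$. So at most $|C_X(x)|$ pairs have product $x$.
\end{proof}

By a \emph{module} we always mean a finite module of odd order. We allow mixed characteristic. We need the following part of the structure theory of primitive solvable linear groups; see \cite[Corollary 1.10]{MW} and \cite[Theorem 2.1]{YVV}.

\begin{lemma}\label{primitive}
Let $V$ be a finite vector space over $\F_p$ with $p$ odd, and let $H$ be a solvable, irreducible and primitive subgroup of $\GL(V)$. Suppose that $F=F(H)$ is non-trivial of odd order. Put $Z=Z(F)$ and $A=C_H(Z)$.
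\begin{enumerate}
\item[(i)] $Z$ spans a field $\F_q$ in ${\rm End}(V)$. The group $H$ acts $\F_q$-semilinearly, and $H/A$ embeds in ${\rm Aut}(\F_q)$.
\item[(ii)] $[F:Z]=e^2$, where $e$ divides $\dim_{\F_q}V$. In particular, $|V|\ge q^e$.
\item[(iii)] $F/Z$ is a faithful completely reducible $A/F$-module.
\end{enumerate}
\end{lemma}

Here $Z$ is a non-trivial subgroup of odd order in $\F_q^\times$, so $q\ge7$ and $|Z|\le (q-1)/2$. We note too that a completely reducible subgroup of odd order in $\GL(2,3)$ is a $3$-group, and is therefore trivial.

Finally, we record the usual dichotomy for dihedral groups.

\begin{lemma}\label{dihedral}
Let $s,s'$ be involutions. Then one of the following holds.
\begin{enumerate}
\item[(i)] $\langle ss'\rangle$ contains an involution, and this involution commutes with $s$ and $s'$.
\item[(ii)] $ss'=y^2$ for some $y\in\langle ss'\rangle$, and $r=sy$ is an involution with $s^r=s'$.
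\end{enumerate}
\end{lemma}

\section{Involutions acting on linear groups of odd order}\label{linear}

We begin with a bound which does not involve an automorphism. Its proof follows the pattern of the P\'alfy-Wolf estimates in \cite[\S3]{MW}.

\begin{lemma}\label{pairs}
Let $E$ be a group of odd order, and let $V\ne0$ be a faithful completely reducible $E$-module. Then $w(E)\le |V|^2/2$. If $E\neq1$, then also $|E|\le |V|^2/16$.
\end{lemma}

\begin{proof}
We use induction on $|V|$, and we may assume that $E\ne1$. If $V$ is the direct sum of two non-zero submodules, then $E$ embeds in the direct product of the groups induced on them, and both bounds follow. So let $V$ be irreducible.

Suppose that $V$ is imprimitive, and choose a system of imprimitivity $V=V_1\oplus\dots\oplus V_n$ with $n>1$ minimal. Then $E\le E_1\wr S$, where $E_1$ is an irreducible group of odd order on $V_1$ and $S$ is a primitive permutation group of odd order and degree $n$. We have $E_1\ne1$, as otherwise $E$ would preserve a diagonal subspace. Hence $k(E_1)\ge3$. Also $S=W\rtimes S_0$, where $|W|=n$ and $W$ is a faithful irreducible $S_0$-module. By induction $w(S)\le n^4/2$ and $|S|\le n^3$. Therefore
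$$|E|\le n^3\,|V|^2/16^{n}\le |V|^2/16 .$$

Let $(g,h)$ be a commuting pair in $S$, and suppose that $\langle g,h\rangle$ has $r$ orbits. View commuting pairs as homomorphisms from $\mathbb Z^2$, and note that the point stabilizers in $\mathbb Z^2$ are again isomorphic to $\mathbb Z^2$. An orbit of length $l$ then contributes a factor $|E_1|^{l-1}w(E_1)$ to the number of commuting pairs of $E_1\wr S$ lying over $(g,h)$. So that number is $|E_1|^nk(E_1)^r$. If $(g,h)\ne(1,1)$, then $r\le n-2$. It follows that
$$w(E)\le w(E_1)^n\Bigl(1+\frac{w(S)}9\Bigr)\le \frac{|V|^2}{2^n}\Bigl(1+\frac{w(S)}9\Bigr).$$
It remains to check that $1+w(S)/9\le2^{n-1}$. For $n\ge11$ this follows from $w(S)\le n^4/2$. For $n=3,5,7,9$ we have $|S|\le3,5,21,27$ respectively, and it follows from $w(S)\le|S|^2$.

Now let $V$ be primitive. We use the notation of Lemma \ref{primitive} with $H=E$, and put $f=[E:A]$. Then $f$ is odd and $q\ge3^f$. Hence $f\le q^{1/3}$, and either $f=1$ or $8f\le q$. In both cases $f\le q/7$.

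Suppose that $e=1$, so that $A=Z$. Then $|E|\le f(q-1)/2\le q^2/16$. An element $g\in E\setminus Z$ induces a field automorphism of order at least $3$, so $|C_Z(g)|\le q^{1/3}/2$. Counting commuting pairs in each of the $f^2$ pairs of cosets of $Z$, we get
$$w(E)\le \frac{q^2}4+(f^2-1)\,\frac q2\cdot\frac{q^{1/3}}2\le\frac{q^2}2 .$$

Suppose that $e\ge3$. Then $|F|\le qe^2/2$, and $|A/F|\le w(A/F)\le e^4/2$ by induction. Since $e^4/14\le7^{e-2}$, we have $qfe^4/2\le q^e$. Thus
$$w(E)\le |F|^2\,w(A/F)\,f^2\le\tfrac12\bigl(qfe^4/2\bigr)^2\le |V|^2/2 .$$
Similarly $|E|\le e^2q^e\le|V|^2/16$, because $16e^2\le7^e$.
\end{proof}

For a group $X$ of odd order acted on by $\langle t\rangle$, define
$$\omega(X)=\max\bigl\{\,i(X),\ i(X)^2\cp(X)\,\bigr\}.$$
The second entry equals $w(X)/|C_X(t)|^2$, and it is the one we need later. The first is included for the sake of the induction. Clearly $\omega(X)\le i(X)^2$, and Lemma \ref{gallagher} gives
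\begin{equation}\label{sub}
\omega(X)\le\omega(N)\,\omega(X/N)
\end{equation}
for every $t$-invariant normal subgroup $N$.

\begin{lemma}\label{swap}
Let $B$ have odd order, and let $V$ be a $B\langle t\rangle$-module which is faithful and completely reducible for $B$. Suppose that $V=U\oplus U^t$ for a non-zero $B$-submodule $U$. Then $\omega(B)\le|C_V(t)|^2/2$.
\end{lemma}

\begin{proof}
Let $B_1$ be the group induced by $B$ on $U$. An element inverted by $t$ is determined by its action on $U$, so $i(B)\le|B_1|$. Also $\cp(B)\le\cp(B_1)$. Hence $\omega(B)\le w(B_1)\le|U|^2/2$ by Lemma \ref{pairs}. Finally, $|C_V(t)|=|U|$.
\end{proof}

\begin{prop}\label{key}
Let $E$ have odd order, and let $V$ be an $E\langle t\rangle$-module which is faithful and completely reducible for $E$. Then $\omega(E)\le|C_V(t)|^2$. In particular,
$$w(E)\le |C_E(t)|^2\,|C_V(t)|^2 .$$
\end{prop}

\begin{proof}
We use induction on $|V|$. Changing the sign of the action of $t$ on $V$ shows that the proposition also gives $\omega(E)\le|[V,t]|^2$, and we may use this form for smaller modules.

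By \eqref{sub} and Clifford's theorem, we may assume that $E=[E,t]\ne1$. Put $H=E\langle t\rangle$. Then $O_2(H)=1$, so $H$ is faithful on $V$ and $F(H)=F(E)$. Since $[H:E]=2$ and $|V|$ is odd, $V$ is completely reducible for $H$. If $V=V_1\oplus V_2$ with non-zero $H$-submodules $V_i$, we apply induction to $E/C_E(V_1)$ on $V_1$ and to $C_E(V_1)$ on $V_2$, and use \eqref{sub}. So we may assume that $H$ is irreducible.

\medskip
\noindent\emph{Case 1: $H$ is primitive.} We use the notation of Lemma \ref{primitive}, and put $W=F/Z$. As $H/A$ is Abelian, $E=[E,t]\le A$. So $W$ is a faithful completely reducible $E/F$-module, and induction gives
$$\omega(E)\le i(F)^2\,|C_W(t)|^2=i(Z)^2\,|W|^2=\bigl(i(Z)e^2\bigr)^2 .$$

Suppose that $t$ does not centralize $Z$. Then $q=q_0^2$, and $t$ induces $\lambda\mapsto\lambda^{q_0}$ on $\F_q$. Thus $|C_V(t)|=|V|^{1/2}\ge q_0^e$. Also $i(Z)$ is an odd divisor of $q_0+1$, so $i(Z)\le q_0$. Since $e$ is odd, we have $e^2\le3^{e-1}\le q_0^{e-1}$, and the result follows.

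Suppose that $t$ centralizes $Z$, so that $\omega(E)\le e^4$. We claim that $\dim C_V(t)\ge\frac13\dim V$ (this is a special case of \cite[Theorem 4]{GR}). Since $C_H(F)\le F$, the involution $t$ inverts some $y\in F\setminus Z$. This element is conjugate in $F$ to $\zeta y$ for some $1\ne\zeta\in Z$. So its eigenspaces for $1,\zeta,\zeta^2$ have the same dimension, and $\dim C_V(y)\le\frac13\dim V$. On the other hand, $y$ fixes each vector which is negated by both of the conjugate involutions $t$ and $ty$. Thus $\dim C_V(y)\ge\dim V-2\dim C_V(t)$, and the claim follows.

Hence $|C_V(t)|\ge7^{e/3}$, which is at least $e^2$ unless $e=3$. If $e=3$, then $E/F$ is a completely reducible subgroup of $\GL(2,3)$, so $E=F$. Then $i(E)\le9$ and $\cp(E)=\frac19+\frac89\cdot\frac13=\frac{11}{27}$. So $\omega(E)\le33<7^2$.

\medskip
\noindent\emph{Case 2: $H$ is imprimitive.} Write $V$ as a direct sum of $n>1$ subspaces of size $v$ which are permuted primitively by $H$. If $E$ fixes each summand, then $n=2$ and Lemma \ref{swap} applies. Otherwise $E$ is transitive, so $n$ is odd and $t$ fixes a summand $V_0$. As $E=[E,t]$, no involution of $H$ fixes every summand. So the kernel $B$ of the permutation action lies in $E$.

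Let $j$ be the number of pairs of summands interchanged by $t$. Grouping the summands into $t$-orbits decomposes $V$ as a $B\langle t\rangle$-module. Take the successive kernels of $B$ on these pieces. Apply induction to each fixed summand and Lemma \ref{swap} to each pair. By \eqref{sub},
\begin{equation}\label{base}
\omega(B)\le 2^{-j}\,|C_V(t)|^2 .
\end{equation}

Let $S=E/B$, and let $W$ be the regular normal subgroup of the primitive solvable group $H/B$. Then $S=W\rtimes S_0$, where $S_0$ is the stabilizer of $V_0$, and $S_0\langle t\rangle$ is faithful and irreducible on $W$. Put $a=|C_W(t)|$ and $d=|[W,t]|\ge3$. Then $n=ad$ and $j=(n-a)/2\ge n/3$. By induction,
$$\omega(S)\le\omega(W)\,\omega(S_0)\le d^2\min(a,d)^2\le n^2 .$$

Suppose that $a>1$. By \eqref{sub} and \eqref{base}, it suffices to show that $\omega(S)\le2^j$. If $n\ge30$, then $n^2\le2^{n/3}$. If $n=9$, then $S_0=1$, which contradicts irreducibility. The remaining possibilities for $(a,d)$ are $(5,5)$, $(3,9)$ and $(9,3)$. For these the required inequalities are $625\le2^{10}$, $729\le2^{12}$ and $81\le2^9$.

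We are left with $a=1$. Now $t$ acts as $-1$ on $W$ and so centralizes $S_0$. Thus $S=[S,t]=W$, and $n=2j+1$ is prime by primitivity. Moreover
$$|C_V(t)|^2=\kappa\,v^{n-1},\qquad\text{where }\kappa=|C_{V_0}(t)|^2 .$$
If $B=1$, then $\omega(E)=n^2\le3^{n-1}$ and we are done. Otherwise the group $B_0$ induced by $B$ on $V_0$ is non-trivial. Then $|B_0|\le v^2/16$ by Lemma \ref{pairs}, and $i(B_0)\le\kappa$ by induction. An element of $B$ inverted by $t$ is determined by its actions on $V_0$ and on one summand from each pair. Hence
$$i(E)=n\,i(B)\le n\,i(B_0)\,|B_0|^j\le\kappa\,v^{n-1}.$$

It remains to bound $w(E)/|C_E(t)|^2$. Note that $C_E(t)=C_B(t)$. Each $g\in E\setminus B$ is transitive on the summands, so $C_B(g)$ embeds in $B_0$. Counting commuting pairs in each pair of cosets of $B$ gives
\begin{equation}\label{cosets}
w(E)\le w(B)+(n^2-1)\,|B|\,|B_0| .
\end{equation}
We also claim that
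\begin{equation}\label{twocosets}
i(B)^2\le|B|\,i(B_0).
\end{equation}
Take a conjugate $t'$ of $t$ with $t'B\ne tB$. There are $i(B)^2$ pairs of involutions $(s,s')\in tB\times t'B$, and their products lie in a single non-trivial coset of $B$ in $E$. Suppose that $(s,s')$ and $(s_1,s_1')$ have the same product $g$. Then $ss_1$ lies in $C_B(g)$ and is inverted by $s$. As $C_B(g)$ embeds in $B_0$ and $s$ is $B$-conjugate to $t$, there are at most $i(B_0)$ possibilities for $ss_1$. This proves \eqref{twocosets}.

Since $|B|/|C_B(t)|^2=i(B)^2/|B|$, we conclude from \eqref{base}, \eqref{cosets} and \eqref{twocosets} that
$$\frac{w(E)}{|C_E(t)|^2}\le\frac{\kappa\,v^{n-1}}2+(n^2-1)\,\frac{\kappa\,v^2}{16}\le\kappa\,v^{n-1},$$
where the last step uses $n^2-1\le8v^{n-3}$.
\end{proof}

\section{Theorem \ref{odd}: Subgroups without inverted elements}\label{oddproof}

By a theorem of Gasch\"utz, $F(L)/\Phi(L)$ is a faithful completely reducible module for $L/F(L)$. So part (ii) of Theorem \ref{odd} is immediate from Proposition \ref{key}.

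For part (i) we prove that $w(D)\le|C_L(t)|^2$ by induction on $|L|$. If $D=L$, then $t$ centralizes $L$ and the claim is clear. Otherwise, choose a $t$-invariant normal subgroup $N$ of $L$ which is maximal subject to $DN\ne L$. Put $X=DN$, and let $R$ be the core of $X$ in $L$. Then $N\le R$.

Suppose first that $R\ne N$. By the maximality of $N$ we have $L=DRR^t$, and so $L=XX^t$. Put $Y=X\cap X^t$, a proper $t$-invariant subgroup of $L$. The map $Yg\mapsto(Xg,X^tg)$ is a bijection from the cosets of $Y$ to the pairs consisting of a coset of $X$ and a coset of $X^t$. The $t$-invariant cosets of $Y$ correspond to the pairs $(Xg,X^tg^t)$, so there are $[L:X]$ of them. These are precisely the cosets which meet $C_L(t)$. Hence
$$[C_L(t):C_Y(t)]=[L:X]=[X:Y]\ge[D:D\cap Y].$$
By Lemma \ref{gallagher}, and induction applied to $D\cap Y\le Y$, we get
$$w(D)\le[D:D\cap Y]^2\,w(D\cap Y)\le[C_L(t):C_Y(t)]^2\,|C_Y(t)|^2=|C_L(t)|^2 .$$

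Suppose now that $R=N$. Let $V=M/N$ be a minimal $t$-invariant normal subgroup of $L/N$. Then $V$ is elementary Abelian, and $L=XM$ by the maximality of $N$. The subgroup $C_X(V)$ is normalized by both $X$ and $M$, so it equals $N$. In particular $X\cap M=N$. Thus
$$E=L/M\cong X/N\cong D/(D\cap N)$$
acts faithfully on $V$, and the action is completely reducible by Clifford's theorem. Applying induction to $D\cap N\le N$ and Proposition \ref{key} to $E$, we get
$$w(D)\le w(D\cap N)\,w(E)\le|C_N(t)|^2\,|C_V(t)|^2\,|C_E(t)|^2=|C_L(t)|^2 .$$
This proves Theorem \ref{odd}.

\medskip
The simpler inequality $|D|\le|C_L(t)|$ can fail. Let $E$ be the extraspecial group of order $27$ generated by a cyclic permutation matrix and ${\rm diag}(1,2,4)$ in $\SL(3,7)$. Let $L=\F_7^3\rtimes E$, and let $t$ be induced by the negative of the permutation matrix of $(2\,3)$. The vector $v=(3,1,1)$ is inverted by $t$ and has trivial stabilizer in $E$. So $D=E^v$ satisfies $D\cap D^t=1$, although $|D|=27$ and $|C_L(t)|=21$.

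\section{Theorem \ref{main}: Some reductions}\label{reductions}

Call two involutions of $G$ \emph{near} if some involution commutes with both of them, and \emph{far} otherwise. If every involution centralizer has order at most $c$, then fewer than $c^2$ involutions are near a given one. Non-conjugate involutions are near, by Lemma \ref{dihedral}. So if $G$ has more than one class of involutions, then each class has size less than $c^2$, and $|G|<c^3$. This is the argument of \cite{BF}.

If there is only one class, then Theorem \ref{main} follows from Theorem \ref{oneclass}, because
$$c^2+2+3(m-1)(c-m)\le c^2+2+\tfrac34(c-1)^2<\tfrac74c^2 .$$
The proof of Theorem \ref{oneclass} rests on three lemmas, which hold in any finite group $G$.

\begin{lemma}\label{far}
Let $s$ and $s'$ be far involutions.
\begin{enumerate}
\item[(i)] $C_G(ss')$ contains no involution.
\item[(ii)] If $y$ is centralized by one of $s,s'$ and inverted by the other, then $y^2=1$.
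\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $L=C_G(ss')$. Then $s$ normalizes $L$, and $s\notin L$ because $s$ and $s'$ do not commute. Suppose that $u\in L$ is an involution. It is not conjugate to $s$ in $L\langle s\rangle$, so by Lemma \ref{dihedral} some involution $u'\in L\langle s\rangle$ commutes with both $u$ and $s$. Then one of $u,u',su'$ is an involution of $L$ which commutes with $s$. It also commutes with $s'$, a contradiction.

(ii) The group $\langle s,s'\rangle$ permutes $\{y,y^{-1}\}$, and $ss'$ is a square in this group by Lemma \ref{dihedral}. So $ss'$ centralizes $y$. But it also inverts $y$.
\end{proof}

The Klein $4$-group enters through the next lemma.

\begin{lemma}\label{klein}
Let $A=\{1,t,b,z\}$ be a Klein $4$-group, and let $s$ be an involution which is far from each of $t$, $b$ and $z$. Put $x=ts$ and $L=C_G(x)$.
\begin{enumerate}
\item[(i)] $L$ contains no involution, and $b$ inverts no non-identity element of $L$.
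\item[(ii)] $t$ is the only involution which inverts $x$ and commutes with $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{far}(i), $L$ contains no involution. The involutions $t$ and $s=tx$ induce the same automorphism of $L$. Put $Q=L\cap L^b$, which is $A$-invariant, and put $C=C_Q(A)$. We show that $Q=C$.

An element of $C_Q(b)$ which is inverted by $t$ is also inverted by $s$. It is therefore trivial, by Lemma \ref{far}(ii) applied to $s$ and $b$. Since $t$ inverts every commutator $[g,t]$, it follows that $t$ centralizes $C_Q(b)$. Thus $C_Q(b)=C$, and in the same way $C_Q(z)=C$. Next, an element of $C_Q(t)$ is centralized by $s$, so it is trivial if $b$ inverts it. Thus $C_Q(t)=C$ as well.

The Brauer-Wielandt formula now gives $Q=C$. We include a direct argument, for use in section \ref{ranked}. Let $g\in Q$. The involutions $t$ and $b^g$ are not conjugate in $QA$, and their product lies in $Qz$. By Lemma \ref{dihedral}, both commute with some involution $z'\in Qz$. As $z'\in C_{QA}(t)=C\times A$, we have $z'=z$. Then $b^g\in C_{QA}(z)=C\times A$, so $b^g=b$ and $g\in C$.

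Any element of $L$ which is inverted or centralized by $b$ lies in $Q$, and so is centralized by $A$. This proves (i). If an involution $t'$ inverts $x$ and commutes with $b$, then $tt'$ is an element of $L$ centralized by $b$. So $t$ both centralizes and inverts $tt'$, and $t'=t$.
\end{proof}

We can now bound the number of points on a line.

\begin{lemma}\label{midpoint}
Let $L$ be a subgroup of odd order which is normalized by an involution $t$. Let $b$ be an involution which inverts no non-identity element of $L$. Then there are at most $|C_G(t)|$ involutions $t'\in tL$ for which $t'b$ has odd order.
\end{lemma}

\begin{proof}
Let $\ell$ be the number of these involutions $t'$. Consider the set
$$P=\{(g,r): g\in L,\ r\text{ is an involution of }G,\ t^{gr}=b\}.$$
Each $t'$ equals $t^g$ for exactly $|C_L(t)|$ elements $g\in L$, and it is conjugated to $b$ by some involution. So $|P|\ge\ell\,|C_L(t)|$. The map $(g,r)\mapsto gr$ sends $P$ into a single coset of $C_G(t)$. It therefore suffices to show that its fibres have size at most $|C_L(t)|$.

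Fix $(g,r)\in P$, and put $D=L\cap L^r$. If $(g',r')$ lies in the same fibre, then $g^{-1}g'=rr'$. This element of $L$ is inverted by $r$, so it lies in $D$, and it determines $(g',r')$. By Lemma \ref{inverted}, applied to the action of $r$ on $D$, the fibre has size at most $\sqrt{w(D)}$.

Suppose that $t^g$ inverts an element $y\in D$. Then $b=t^{gr}$ inverts $y^r\in L$, so $y=1$. Hence Theorem \ref{odd}(i) applies to $D\le L$ and the automorphism induced by $t^g$. It gives $\sqrt{w(D)}\le|C_L(t^g)|=|C_L(t)|$, as required.
\end{proof}

\section{Theorem \ref{main}: The case of one class of involutions}\label{count}

Let $G$, $c$ and $m$ be as in Theorem \ref{oneclass}. Then $m\ge3$, and $G$ has $n=|G|/c$ involutions. Let $\rho\ge1$ be the number of elements of $G$ which have a given involution among their powers. Then $G$ has exactly $n\rho$ elements of even order, and $n(c-\rho)$ of odd order. Put
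$$\nu=1+(m-1)(c-m).$$

\begin{lemma}\label{local}
Let $t$ be an involution of $G$.
\begin{enumerate}
\item[(i)] At most $\nu$ involutions are near $t$.
\item[(ii)] There are at most $(m-1)\rho$ involutions $s$ such that $ts$ has even order.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Exactly $m$ involutions commute with $t$. Let $s$ be any other involution near $t$. Then $ts\in C_G(u)$ for one of the $m-1$ involutions $u\ne t$ of $C_G(t)$, and $(ts)^2\ne1$. Each $C_G(u)$ has $c-m-1$ elements with non-trivial square. The total is at most $m+(m-1)(c-m-1)=\nu$.

(ii) The involution $u$ of $\langle ts\rangle$ commutes with $t$ and $s$. If $u=t$, then $t$ and $s$ commute, so $ts=u=t$, which is absurd. So there are at most $m-1$ choices for $u$, and then at most $\rho$ choices for $ts$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oneclass}]
Let $\cQ$ be the set of triples of involutions $(t,b,s)$ in which $t$ and $b$ are distinct and commute, and $s$ is far from each of $t$, $b$ and $tb$. By Lemma \ref{local}(i),
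\begin{equation}\label{lower}
|\cQ|\ge n(m-1)(n-3\nu).
\end{equation}

For $x\in G$, let $\cQ_x$ be the set of triples in $\cQ$ with $ts=x$. Fix $x$ with $\cQ_x$ non-empty. Then $L=C_G(x)$ has odd order by Lemma \ref{klein}(i), and so does $x$. Let $\cT$ be the set of involutions which invert $x$. For any $t\in\cT$, this is the set of involutions in $tL$. Let $\cB$ be the set of second entries of the triples in $\cQ_x$.

By Lemma \ref{klein}(ii), the entry $b$ of a triple in $\cQ_x$ determines $t$, and hence also $s=tx$. On the other hand, each $t\in\cT$ occurs in at most $m-1$ of these triples. Thus
\begin{equation}\label{neighbours}
|\cQ_x|=|\cB|\le(m-1)|\cT| .
\end{equation}

We count the pairs $(t',b)\in\cT\times\cB$ according to the parity of the order of $t'b$. By Lemmas \ref{klein}(i) and \ref{midpoint}, each $b\in\cB$ lies in at most $c$ pairs for which the order is odd. By Lemma \ref{local}(ii), each $t'\in\cT$ lies in at most $(m-1)\rho$ pairs for which it is even. Using \eqref{neighbours}, we obtain
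$$|\cT|\,|\cB|\le c\,|\cB|+(m-1)\rho\,|\cT|\le(m-1)(c+\rho)\,|\cT| .$$
So $|\cQ_x|\le(m-1)(c+\rho)$. Summing over the elements $x$ of odd order gives
$$|\cQ|\le n(c-\rho)(m-1)(c+\rho).$$
Comparing this with \eqref{lower}, we find that
$$n\le c^2-\rho^2+3\nu\le c^2+2+3(m-1)(c-m).$$
This proves Theorem \ref{oneclass}, and with it Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fitting}]
By Theorem \ref{main} we may assume that $G$ contains no Klein $4$-group. Its Sylow $2$-subgroups are then cyclic or generalized quaternion. Let $t$ be an involution, and put $O=O_{2'}(G)$. Burnside's transfer theorem in the first case, and the Brauer-Suzuki theorem \cite{BS} in the second, give $G=OC_G(t)$. Since $F(O)\le F(G)$, Theorem \ref{odd}(ii) yields
$$[G:F(G)]\le[G:O]\,[O:F(O)]\le[C_G(t):C_O(t)]\,|C_O(t)|^2\le|C_G(t)|^2 .$$
For the last assertion, a non-Abelian simple group has even order and trivial Fitting subgroup.
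\end{proof}

\section{Groups of finite Morley rank}\label{ranked}

We use the following standard facts, for which see \cite{BN}. The rank is definable and additive. A definable group with no involutions is uniquely $2$-divisible. If $s$ and $s'$ are involutions, then the smallest definable subgroup $d(ss')$ containing $ss'$ is Abelian and is inverted by $s$ and $s'$.

It follows that Lemma \ref{dihedral} holds with $d(ss')$ in place of $\langle ss'\rangle$. In particular, if an involution $t$ normalizes a definable subgroup $L$ with no involutions, then the involutions of $tL$ are conjugate under $L$. Lemmas \ref{far} and \ref{klein} also hold, with the same proofs (in Lemma \ref{far}(ii), replace $\langle s,s'\rangle$ by the stabilizer of $\{y,y^{-1}\}$). We have no analogue of Theorem \ref{odd}, since definable groups with no involutions are not known to be solvable. We use a cruder estimate in its place, and this is why the factor in Theorem \ref{morley} is $4$.

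\begin{proof}[Proof of Theorem \ref{morley}]
Let $n=\rk G$, let $\gamma$ be the largest rank of an involution centralizer, and suppose that $n>4\gamma$. The involutions near a given one form a set of rank at most $2\gamma$, while each class of involutions has rank at least $n-\gamma>2\gamma$. Since non-conjugate involutions are near, there is only one class, and it has rank $n-\gamma$.

Let $\mu$ be the rank of the non-empty set of involutions other than $t$ which commute with a given involution $t$. Define $\cQ$ and $\cQ_x$ as in section \ref{count}. Then $\rk\cQ=2(n-\gamma)+\mu$, so there is an $x\in G$ with $\rk\cQ_x\ge n-2\gamma+\mu$. For this $x$ define $L$, $\cT$ and $\cB$ as before, and put $\lambda=\rk L$ and $\tau=\rk\cT$. As in \eqref{neighbours}, we have $\rk\cQ_x=\rk\cB\le\tau+\mu$. Hence
$$\tau>2\gamma\qquad\text{and}\qquad\rk\cB>2\gamma .$$

The near pairs in $\cT\times\cB$ form a set of rank at most $\tau+2\gamma<\tau+\rk\cB$. So for some $b\in\cB$, the members of $\cT$ which are far from $b$ form a set of rank $\tau$. Each of them is conjugated to $b$ by an involution. Fix $t\in\cT$, and form the set $P$ from the proof of Lemma \ref{midpoint}. Since $\rk C_L(t)=\lambda-\tau$, we have $\rk P\ge\lambda$. So some fibre of the map $(g,r)\mapsto gr$ has rank at least $\lambda-\gamma$.

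Take $(g,r)$ in this fibre, and put $D=L\cap L^r$ and $t'=t^g$. As in the proof of Lemma \ref{midpoint}, the fibre embeds definably in $D$, and $t'$ inverts no non-identity element of $D$. Thus $\rk D\ge\lambda-\gamma$, and $t'$ centralizes the $t'$-invariant subgroup $D\cap D^{t'}$. Since $DD^{t'}\subseteq L$, we get
$$\lambda\ge2\rk D-\rk(D\cap D^{t'})\ge2(\lambda-\gamma)-(\lambda-\tau).$$
So $\tau\le2\gamma$, a contradiction.
\end{proof}

\end{document}
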